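\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
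\newcommand{\wh}{\widehat}
\newcommand{\RA}{R\Gamma_{A_{\inf}}(X/Y)}

\begin{document}

\title{Relative $A_{\inf}$-cohomology without formal models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every smooth proper morphism of $p$-adic rigid spaces has a relative $A_{\inf}$-cohomology which is almost perfect and commutes with base change. This extends the theory of Gaisin-Koshikawa, with no hypothesis on the reduction, the dimension or the prime. In place of a formal model we show that a smooth space is locally, up to an arbitrarily small error, a cohomological retract of a polydisc over a perfectoid space. It follows that the elementary divisors of integral de Rham cohomology vary continuously in families.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper extends relative $A_{\inf}$-cohomology from smooth morphisms of formal schemes to \emph{all} smooth proper morphisms of rigid spaces. Fix a complete algebraically closed extension $C$ of $\mathbb{Q}_p$, with ring of integers $\cO$ and maximal ideal $\fm$. To a proper smooth formal $\cO$-scheme, Bhatt-Morrow-Scholze \cite{BMS} attach a perfect complex of $A_{\inf}$-modules which specializes to
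\begin{enumerate}
\item the integral de Rham cohomology of the formal scheme, and
\item the $p$-adic \'etale cohomology of its generic fiber.
\end{enumerate}
The semistable case is due to \v{C}esnavi\v{c}ius-Koshikawa \cite{CK}, and the interpretation by prisms to Bhatt-Scholze \cite{BS}. Gaisin-Koshikawa \cite{GK} treat a proper smooth morphism $\fX\to\fY$ of formal schemes. Their complex lives on the pro-\'etale site of the generic fiber of $\fY$. It recovers the \'etale pushforward after inverting $\mu$, and it is almost isomorphic to the $q$-crystalline pushforward (cf.\ Theorems 1.1 and 1.2 in loc.cit.). From this they deduce that it is almost isomorphic to a perfect complex and satisfies base change.

Each of these theories starts from a good model. Now let $f\colon X\to Y$ be a smooth proper morphism of rigid spaces over $C$, of relative dimension $d$. Its \'etale and de Rham pushforwards are always defined, but a smooth model rarely exists: the Legendre family has none. Semistable models are not known to exist in general, even when $Y$ is a point. We therefore look for an integral theory built from $f$ alone.

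There is a natural candidate. Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space over $Y$, and put $A_S=W(R^{\flat+})$ and $X_S=X\times_YS$. Let $\Prism_{X_S}$ be the $(p,\xi)$-completed sheafification, in the analytic topology of $X_S$, of the derived prismatic cohomology $U\mapsto\Prism_{\cO^+(U)/A_S}$. We set
\[
\RA(S):=\varphi^*R\Gamma(X_S,\Prism_{X_S}).
\]
This is a complex of $A_S$-modules with a Frobenius, functorial in $X$ and $S$. The difficulty is to prove any finiteness. Modulo $p$, the stalks of $\cO^+$ are quotients of valuation rings which may have defect, and their modules of differentials are not finitely generated.

We call a complex of $R^+/p^n$-modules \emph{almost perfect} if multiplication by each $\epsilon\in\fm$ factors through a perfect complex. A derived $(p,\xi)$-complete complex of $A_S$-modules is almost perfect if its reduction modulo $(p,\xi)$ is. Almost isomorphisms are also tested on this reduction. Recall that strictly totally disconnected perfectoid spaces form a basis of the $v$-site of $Y$ \cite[\S7]{Sch17}. Our main result is the following.

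\begin{thm}[Perfectness and base change]\label{thm:main}
Let $f\colon X\to Y$ be a smooth proper morphism of rigid spaces over $C$, and let $S\to Y$ be strictly totally disconnected.
\begin{enumerate}
\item The complex $\RA(S)$ is almost perfect.
\item For every affinoid perfectoid $S'\to S$, the map
\[
\RA(S)\,\wh\otimes^{L}_{A_S}A_{S'}\to\RA(S')
\]
is an almost isomorphism.
\end{enumerate}
\end{thm}

The base $Y$ may be singular or non-reduced. To describe the specializations, let $\cW^j\subset\Omega^j_{X_S/S}$ be the sheaf of forms whose K\"ahler seminorm, in the sense of Temkin \cite{Tem16}, is everywhere less than $1$ (cf.\ \S\ref{sec:W}).

\begin{thm}[Comparisons]\label{thm:comp}
In the situation of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}
\item The complex $\RA(S)\otimes^L_{A_S,\theta}R^+$ is almost isomorphic to $R\Gamma(X_S,\cW^\bullet)$. After inverting $p$ it is $R\Gamma_{\mathrm{dR}}(X_S/S)$.
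\item There is a natural isomorphism
\[
\RA(S)[\tfrac1\mu]\cong\bigl(R\Gamma(X_S,\bZ_p)\,\wh\otimes^L_{\underline{\bZ}_p(S)}A_S\bigr)[\tfrac1\mu].
\]
\item If $X_S$ is the generic fiber of a smooth formal $R^+$-scheme $\fX$, then $\varphi^*R\Gamma_{\Prism}(\fX/A_S)\to\RA(S)$ is an almost isomorphism. Here $S$ may be any affinoid perfectoid space over $Y$.
\end{enumerate}
\end{thm}

The source in (3) is the value at $S$ of the $q$-crystalline pushforward. Thus our complex agrees with that of \cite{GK}, up to almost isomorphism, whenever the latter is defined by a smooth model.

Let us explain the proof of Theorem \ref{thm:main}. By the Hodge-Tate comparison, it is a statement about the sheaves $\cW^j$. On the generic fiber of a small smooth formal scheme, the toric coordinates $t=(t_1,\dots,t_d)$ have the following property: the action of the polydisc $\{|g_i-1|<1\}\subset\bG_m^d$ on the torus lifts to the space. We show that this remains true without a model, provided one gives up an arbitrarily small part of the radius.

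\begin{thm}\label{thm:introchart}
In the situation of Theorem \ref{thm:main}, let $0\neq\varpi\in\fm$. Every point of $X_S$ has arbitrarily small neighbourhoods with an \'etale map $t$ to $\bG_{m,S}^d$ along which the action of $G=\{|g_i-1|\le|\varpi|\}$ lifts to a local action.
\end{thm}

The precise statement is Theorem \ref{thm:chart}. Given such coordinates, let $T$ be the perfectoid space obtained by extracting all $p$-power roots of $t$. The action gives a map $G\times T\to X_S$ from a polydisc over a perfectoid space, where the cohomology of $\cW^j$ can be computed. We then go back by the following steps:
\[
G\times T\ \xrightarrow{\ \text{normalized trace},\ \wedge\dlog t\ }\ G\times U\ \xrightarrow{\ \text{coefficient of }dg\text{ at }g=1\ }\ U .
\]
The normalized trace has a large denominator, but the form $\dlog t_1\wedge\dots\wedge\dlog t_d$ absorbs it exactly. The whole round trip is multiplication by $\varpi^d$. As $|\varpi|$ can be taken close to $1$, no information is lost in the almost category.

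We next describe an application. Suppose that $Y$ is affinoid, with Berkovich space $[Y]$, and write $X_y$ for the geometric fiber at $y\in[Y]$. The module $H^i(X_y,\cW^\bullet/p^n)$ is almost finitely generated. It therefore has elementary divisors $\gamma_1(y)\ge\gamma_2(y)\ge\cdots\ge0$, which tend to $0$ \cite[\S2]{Sch13}.

\begin{thm}[Continuity of torsion]\label{thm:cont}
For all $i$ and $n$, the map $[Y]\to\ell^\infty$, $y\mapsto(\gamma_k(y))_k$, is continuous. If $X_y$ has a proper smooth or semistable model, then the $\gamma_k(y)$ are the elementary divisors of the $i$-th (logarithmic) de Rham cohomology of that model modulo $p^n$. The same statements hold for Hodge cohomology.
\end{thm}

The models of different fibers need not fit into a family.

One expects more than we prove. Semistable reduction would imply that only finitely many $\gamma_k(y)$ are nonzero, and we cannot show this. We also say nothing about the specialization along $A_{\inf}\to W(\cO/\fm)$, which almost mathematics does not see. Resolution of singularities over perfect fields has recently been announced (cf.\ \cite{PS}, including Remark 2 there). We do not use it, and we do not know how to remove the word ``almost'' with its help.

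Several ingredients come from earlier work. Cohomology of bounded functions on affinoids was studied by Bartenwerfer \cite{Bar} and van der Put \cite{vdP}, who treat polydiscs. Proposition \ref{prop:disc} is a version for forms. It is close in spirit to the projective bundle formula for cdh-sheafified forms of Elmanto-Morrow \cite{EM}. Differentials defined by valuations are used by H\"ubner \cite{Hub}, and Merici-R\"ulling-Saito \cite{MRS} construct model-free lattices in the cohomology of the structure sheaf. Heuer \cite{Heu} obtains the rational relative Hodge-Tate theory from smooth spaces over perfectoid bases. Our charts are a form of Dwork's generic disc, the normalized traces are Tate's, and the final compactness argument is that of Cartan-Serre and Kiehl. Finally, we rely on the work of Gabber-Ramero \cite{GR} and Bouis \cite{Bou} on valuation rings.

\section*{Outline}

Section \ref{sec:prelim} introduces the sheaves $\cW^j$ and proves a gluing lemma. Section \ref{sec:local} contains the local arguments: the computation for discs, the charts, and the retraction. Section \ref{sec:perf} deduces perfectness and base change for $\cW^j$. Theorems \ref{thm:main} and \ref{thm:comp} are proved in Section \ref{sec:prism}, and Theorem \ref{thm:cont} in Section \ref{sec:app}.

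\section*{Additional notation}

The symbols $A_{\inf}$, $\varphi$, $\theta$, $\mu$ and $\xi=\mu/\varphi^{-1}(\mu)$ are as in \cite{BMS}. Prismatic cohomology is taken with respect to the ideal $(\xi)$, and we trivialize Breuil-Kisin twists by $\xi$. For a complex $M$, the quotient $M/p^n$ is derived. For a ring or sheaf of rings $B$ over $\cO$, the notation $\Omega^j_{B/\cO}/p^n$ means the ordinary quotient. We write $\bB^e$ for the closed unit polydisc, with coordinates $s=(s_1,\dots,s_e)$, and $\res$ for restriction maps. Properness is understood in Kiehl's sense, which agrees with the usual one by \cite{Tem00}. We often use that $|C^\times|$ is dense in $\mathbb{R}_{>0}$.

\section{Preliminaries}\label{sec:prelim}

The purpose of this section is to define the sheaves $\cW^j$. The one non-formal point is that traces do not increase the K\"ahler seminorm (Lemma \ref{lem:trace}). Throughout, $S=\Spa(R,R^+)$ is an affinoid perfectoid space over $\Spa(C,\cO)$.

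\subsection{Smooth spaces over a perfectoid base}

We use smooth adic spaces $Z$ over $S$ as in \cite[\S IV.4]{FS}. They are sousperfectoid, the sheaf $\Omega^1_{Z/S}$ of continuous differentials is a vector bundle, and the Jacobian criterion holds. By an affinoid we mean the spectrum of a sousperfectoid ring, topologically of finite type over $R$. Vector bundles on affinoids are acyclic.

If $Z$ is qcqs, its rank one points form a compact Hausdorff space $[Z]$, with a continuous closed map $\beta\colon|Z|\to[Z]$. For $z\in[Z]$, let $H(z)$ be the completed residue field and let $\bar z=\beta^{-1}(z)$ be the closure of $z$. A \emph{neighbourhood} of $z$ is a quasi-compact open subset containing $\bar z$. The \emph{interior} of a quasi-compact open $U$ is the open subset $\{z:\bar z\subset U\}$ of $[Z]$. We call $Z$ \emph{good} if each $z$ has an affinoid neighbourhood. In that case $\bar z$ is the cofiltered limit of its affinoid neighbourhoods $V$.

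By \cite[Proposition 11.23, Lemma 15.6]{Sch17}, qcqs \'etale spaces over $\bB^e\times\bar z$, and maps between them, extend to $\bB^e\times V$ for small $V$. The extension is unique after shrinking $V$, and the same holds for finite \'etale spaces. We refer to this as \emph{spreading out}.

\begin{lem}\label{lem:proper}
Let $f\colon X\to Y$ be smooth and proper of relative dimension $d$, and let $S\to Y$ be strictly totally disconnected. Let $z\in[X_S]$.
\begin{enumerate}
\item The space $X_S$ is good, and $\bar z=\Spa(H(z),H(z)^+)$, where $H(z)^+$ is the integral closure of $R^++H(z)^{\circ\circ}$.
\item Let $t$ be an \'etale map from a neighbourhood of $z$ to $\bG^d_{m,S}$. Then $z$ has a basis of neighbourhoods which are finite \'etale, via $t$, over rational subsets of closed polyannuli.
\item Every open cover of $[X_S]$ has a finite open refinement in which no $d+2$ members meet.
\end{enumerate}
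\end{lem}

\begin{proof}
(1) After a clopen partition of $S$, we may assume that $Y$ is affinoid and that $X$ has finite affinoid covers $U_i\Subset_YV_i$. Suppose that $z$ lies over $U_i$. Then $\cO(V_i)$ has topological generators over $\cO(Y)$ which are topologically nilpotent at $z$. Hence $\Spa(H(z),H(z)^+)$ maps to $V_{i,S}$. By separatedness its image is all of $\bar z$.

(2) Let $w=t(z)$. The description in (1) also holds for $\bar w$, and $H(z)/H(w)$ is finite. So $\bar z\to\bar w$ is finite \'etale. It spreads out to a finite \'etale cover $V$ of a rational neighbourhood of $w$. The maps $\bar z\to X_S$ and $\bar z\to V$ spread out to mutually inverse maps between neighbourhoods of $z$ in $V$ and in $X_S$.

(3) The space $[S]=\pi_0(S)$ is profinite, and the fibers of $[X_S]\to[S]$ have covering dimension at most $d$ \cite[Theorem 3.2.6]{Ber}. On a fiber, choose a finite closed refinement in which no $d+2$ members meet. Enlarge its members to open subsets of $[X_S]$ with the same nerve. These cover the preimage of a clopen subset of $[S]$. We conclude by compactness of $[S]$.
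\end{proof}

\subsection{The K\"ahler seminorm}

We use the following theorem. It says that valuation rings over $\cO$ are $p$-Cartier smooth \cite{Bou}. Part (1) goes back to \cite[\S6.5]{GR}.

\begin{thm}[Gabber-Ramero, Bouis]\label{thm:bouis}
Let $V$ be a valuation ring extension of $\cO$, and let $n\ge1$.
\begin{enumerate}
\item The complex $L_{V/\cO}/p^n$ is a flat $V/p^n$-module in degree $0$.
\item The derived de Rham complex of $V/p^n$ over $\cO/p^n$ is the ordinary one.
\item The Frobenius induces an isomorphism $\varphi^*\Prism_{V/A_{\inf}}\cong L\eta_\xi\Prism_{V/A_{\inf}}$.
\end{enumerate}
\end{thm}

Let $K$ be a rank one valued extension of $C$. Let $N^j_K$ be the $p$-adic completion of $\Omega^j_{K^\circ/\cO}$. It is $p$-torsion free by (1), and it does not change when $K$ is completed. We give $\wh\Omega^j_K=N^j_K[\frac1p]$ the norm
\[
\|\omega\|=\inf\{|a|: a\in C,\ \omega\in aN^j_K\}.
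\]
It is submultiplicative for the wedge product. It does not increase under $d$ or under extension of $K$. We have $\|\dlog g\|\le1$ for every $g\in K^\times$.

\begin{lem}\label{lem:gauss}
Give $K(T)$ the Gauss valuation. Write a form on $K(T)$ as $\alpha+dT\wedge\alpha'$, where $\alpha$ and $\alpha'$ involve only differentials of elements of $K$. Its norm is $\max(\|\alpha\|,\|\alpha'\|)$. If $\alpha=\sum_{n\in\bZ}T^n\alpha_n$ with $\alpha_n\to0$ in $\wh\Omega^j_K$, then $\|\alpha\|=\max_n\|\alpha_n\|$.
\end{lem}

\begin{proof}
The ring $K(T)^\circ$ is the localization of $K^\circ[T^{\pm1}]$ at the primitive polynomials. This gives a direct sum decomposition of the differentials, and hence the first claim. A primitive polynomial acts injectively on $M[T^{\pm1}]$ for every $K^\circ$-module $M$. Taking $M=N^j_K/a$ gives the second claim.
\end{proof}

\begin{lem}\label{lem:trace}
Let $L/K$ be a finite extension of complete rank one valued fields over $C$. The trace $\Omega^j_{L/C}\to\Omega^j_{K/C}$ extends to a map $\wh\Omega^j_L\to\wh\Omega^j_K$ of norm at most $1$.
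\end{lem}

\begin{proof}
It suffices to show that $\|\Tr(a\omega)\|\le1$ when $a\in L^\circ$ and $\omega=\dlog b_1\wedge\dots\wedge\dlog b_j$ with $b_i\in L^\times$. Let $0\ne\epsilon\in\fm$ and put
\[
\eta=\Tr_{L(T)/K(T)}\bigl(\dlog(1+\epsilon aT)\wedge\omega\bigr).
\]
This is the image under $\dlog$ of the norm, in Milnor $K$-theory, of the symbol $\{1+\epsilon aT,b_1,\dots,b_j\}$. Indeed, over a Galois closure both the norm and the trace become the sum of the conjugates (cf.\ \cite[\S7.3]{GS}). So $\eta$ is a sum of wedge products of logarithmic forms on $K(T)$, and $\|\eta\|\le1$ for the Gauss valuation.

The polynomial $P=N_{L(T)/K(T)}(1+\epsilon aT)$ has Gauss norm $1$ and constant term $1$. The form $P\eta$ is polynomial in $T$, and its coefficient of $dT$ at $T=0$ is $\epsilon\Tr(a\omega)$. Lemma \ref{lem:gauss} gives $\|\Tr(a\omega)\|\le|\epsilon|^{-1}$. Now let $|\epsilon|\to1$.
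\end{proof}

\subsection{The sheaves $\cW^j$}\label{sec:W}

Let $Z$ be smooth over $S$, let $z$ be a rank one point, and put $K=H(z)$. For an affinoid $U\ni z$, the derivation $\cO(U)\to\wh\Omega^1_K$ is continuous. It is $R$-linear, because $\Omega^1_{R^+/\cO}$ is $p$-divisible. We obtain maps $\Omega^j_{Z/S}(U)\to\wh\Omega^j_K$, and hence seminorms $\|\cdot\|_z$. On an affinoid they are all bounded by one Banach norm.

\begin{defn}
Let $\cW^j=\cW^j_Z\subset\Omega^j_{Z/S}$ be the sheaf of forms $\omega$ with $\|\omega\|_z<1$ at all rank one points $z$. We put $\cQ^j=\Omega^j_{Z/S}/\cW^j$.
\end{defn}

Thus $\cW^0=\cO^{\circ\circ}$ and $\cW^j[\frac1p]=\Omega^j_{Z/S}$. The sheaves $\cW^j$ are stable under $d$ and under wedge product with $\dlog g$ for a unit $g$. They are stable under pullback, including change of the base $S$. By Lemma \ref{lem:trace} they are stable under traces along finite \'etale maps.

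\begin{lem}\label{lem:W}
\begin{enumerate}
\item If $Z$ is affinoid and $\omega\in\Omega^j_{Z/S}(Z)$, then $z\mapsto\|\omega\|_z$ is upper semicontinuous on $[Z]$. In particular $\cW^j=\fm\otimes_\cO\cW^j$.
\item The natural map $\fm\otimes_\cO\Omega^j_{\cO_Z^+/\cO}/p^n\to\cW^j/p^n$ is an isomorphism.
\item If $Z$ is good, then $\Omega^j_{Z/S}$, $\cW^j$ and $\cQ^j$ have no higher direct images under $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\cA=\varinjlim\cO(V)$, over the neighbourhoods of $z$, and let $\cA^\circ=\{g\in\cA:|g(z)|\le1\}$. Then $\cA^\circ/p^n=K^\circ/p^n$. Let $\Lambda$ be the image of $\Omega^j_{\cA^\circ/\cO}$ in $\Omega=\varinjlim\Omega^j_{Z/S}(V)$. The composite
\[
\Omega^j_{\cA^\circ/\cO}/p^n\twoheadrightarrow\Lambda/p^n\to N^j_K/p^n
\]
is an isomorphism, so both maps are. As $\Lambda$ and $N_K^j$ are torsion free and $\Omega=\Lambda[\frac1p]$, we get $\Omega/\Lambda=\wh\Omega^j_K/N^j_K$. A form with $\|\omega\|_z<1$ is therefore a finite sum of forms $\epsilon g_0\,dg_1\wedge\dots\wedge dg_j$ with $\epsilon\in\fm$ and $g_i\in\cA^\circ$. Each of these has seminorm less than $1$ near $z$.

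(2) Let $x\in\bar z$. By (1), the stalk $\cW^j_x$ consists of the germs with $\|\cdot\|_z<1$. The germs have dense image in $\wh\Omega^j_K$. Hence
\[
\cW^j_x/p^n=\fm\otimes N^j_K/p^n,\qquad\cQ^j_x=\wh\Omega^j_K/\fm N^j_K.
\]
We have $\cO^+_x/p^n=K^+/p^n$ for a valuation ring $K^+$ of $K$. The ring $K^\circ$ is a localization of $K^+$, and $\fm K^+=\fm K^\circ$. So the stalk of the source is also $\fm\otimes N^j_K/p^n$.

(3) This is clear for vector bundles. The sheaf $\cQ^j$ is constant on the irreducible space $\bar z$, hence acyclic there. Finally $\Omega\to\cQ^j_z$ is surjective, which gives the claim for $\cW^j$.
\end{proof}

When $Z$ is good, we use (3) to regard these as sheaves on $[Z]$.

\subsection{A gluing lemma}

Our local statements will hold up to an error $\epsilon$. The number of open sets needed to cover the space grows as $|\epsilon|\to1$. The next lemma shows that the total error depends only on the dimension.

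\begin{lem}\label{lem:glue}
Let $E$ be a compact Hausdorff space of covering dimension at most $d$. Let $\mathcal F$ be a sheaf of modules over a ring $\Lambda$, let $\epsilon\in\Lambda$, and let $\cP\subset D(\Lambda)$ be a thick subcategory. Suppose that for each $z\in E$ and each open $W\ni z$, there is an open $z\in W'\subset W$ such that
\[
\epsilon\cdot\res\colon R\Gamma(W,\mathcal F)\to R\Gamma(W',\mathcal F)
\]
factors through an object of $\cP$. Then multiplication by $\epsilon^{d+1}$ on $R\Gamma(E,\mathcal F)$ factors through an object of $\cP$.
\end{lem}

\begin{proof}
A map factors through $\cP$ exactly when it vanishes in the Verdier quotient $D(\Lambda)/\cP$. Call such a map \emph{null}.

Let $\{U_i\}$ be a finite open cover. Choose an open cover $\{V_i\}$ with $\overline V_i\subset U_i$. Each point has an open neighbourhood $W$ which lies in some $V_i$, and which lies in $U_k$ whenever it meets $\overline V_k$. Take $W'\subset W$ as in the hypothesis. Refine the cover by the sets $W'$ to a finite cover $\{U'_a\}$ in which no $d+2$ members meet, and write $U'_a\subset W'_a\subset W_a\subset V_{\tau(a)}$. If $U'_{a_0}\cap\dots\cap U'_{a_q}$ is nonempty, then $W_{a_0}$ lies in every $U_{\tau(a_k)}$. Hence $\epsilon$ times the restriction from $\bigcap_kU_{\tau(a_k)}$ to $\bigcap_kU'_{a_k}$ is null.

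Start with the trivial cover and refine $d+1$ times in this way. Form the alternating \v{C}ech complexes of an injective resolution of $\mathcal F$. Each computes $R\Gamma(E,\mathcal F)$, and the refinement maps represent the identity. Each is filtered by \v{C}ech degree, with at most $d+1$ graded pieces. After multiplication by $\epsilon$, the refinement maps are null on all graded pieces.

Given two composable morphisms of exact triangles, suppose that the first is zero on the third terms and the second is zero on the first terms. Then their composite is zero on the middle terms. By induction on the length of the filtration, the composite of our $d+1$ maps is null.
\end{proof}

The same remark on triangles shows that almost perfect complexes are stable under cones and extensions.

\section{The local analysis of $\cW^j$}\label{sec:local}

In this section we first compute the cohomology of $\cW^j$ on relative polydiscs. We then construct charts, and use them to reduce the local study of $\cW^j$ to polydiscs over perfectoid spaces.

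\subsection{The relative disc}

\begin{prop}\label{prop:disc}
Let $Z$ be a smooth affinoid over $S$, and let $\pi\colon[\bB^e\times Z]\to[Z]$ be the projection.
\begin{enumerate}
\item A form $\sum_{I,J}s^I\,ds_J\wedge\omega_{I,J}$ on $\bB^e\times Z$ lies in $\cW^j$ if and only if every $\omega_{I,J}$ lies in $\cW^{j-|J|}(Z)$.
\item The map $\bigoplus_k\Omega^k_{\bZ[s]}\otimes_\bZ\cQ_Z^{j-k}\to R\pi_*\cQ^j$ is an isomorphism, and $R^i\pi_*\cW^j=0$ for $i>0$.
\end{enumerate}
\end{prop}

\begin{proof}
By induction we may take $e=1$. Part (1) follows from Lemma \ref{lem:gauss}, applied at the Gauss points of the fibers. In (2), the second claim follows from the first.

Fix $z\in[Z]$ and put $K=H(z)$. Let $B\subset P$ be the Berkovich closed unit disc and projective line over $K$. We restrict our sheaves to them from $[\bP^1\times Z]$. The sheaf $\Omega^j$ is acyclic on $B$, which has a basis of affinoid neighbourhoods. Also $B$ has dimension $1$. In view of (1) and proper base change, it is enough to show that $H^1(B,\cW^j)=0$. As $P$ has dimension $1$, every class in this group extends to a class $\kappa\in H^1(P,\cW^j)$.

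\emph{Step 1: Representing $\kappa$ by a single form.} Since $P$ has covering dimension $1$, each open cover has a refinement made of two families of pairwise disjoint open sets. So there are disjoint compact sets $F_1,F_2\subset P$ such that $\kappa$ vanishes on $P\setminus F_1$ and on $P\setminus F_2$. We may assume that both are nonempty and that one of them contains $\infty$.

There is a rational function $h\in K(s)$ with $|h|>1$ on $F_1$ and $|h|<1$ on $F_2$. To see this, pass to a completed algebraic closure and enlarge the two sets to disjoint affinoid subsets of $\bP^1$. Rational functions are dense in the functions on their union \cite[Chapter 2]{FvdP}. Approximate the function with values $p^{-1}$ and $p$ by one with coefficients algebraic over $K$, and take its norm down to $K(s)$.

Perturb the coefficients and shrink $Z$ around $z$. Then $h$ becomes a finite flat map $\bP^1\times Z\to\bP^1\times Z$. The Mayer-Vietoris sequence for the closed cover $\{|h|\le1\}\cup\{|h|\ge1\}$ of $P$ shows that $\kappa$ is the boundary of a section $\omega$ of $\cW^j$ along $\{|h|=1\}$. After shrinking $Z$ again, $\omega$ is a section over
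\[
E=\{\lambda^2\le|h|\le\lambda^{-2}\}\subset\mathbb{A}^1\times Z
\]
for some $\lambda<1$ in $|C^\times|$.

\emph{Step 2: Residues do not increase the seminorm.} Let $Z'\to Z$ be a map of smooth affinoids over $S$. We write $w$ for the coordinate on $E$. For $r=\lambda^{\pm2}$, let $E_r=\{|h(w)|=r\}\subset E\times_ZZ'$. Write a $(j+1)$-form on $E_r$ as $\eta=\alpha+dw\wedge\alpha'$, where $\alpha$ and $\alpha'$ involve only differentials from $Z'$. View $dw\otimes\alpha'$ as a relative $1$-form with values in $\Omega^j_{Z'/S}$. Its trace along $h$ is a Laurent series $\sum_nT^n\,dT\otimes\alpha_n$ on $\{|T|=r\}$. We put $\Res_r\eta=\alpha_{-1}$.

We claim that $\Res_r$ sends $\cW^{j+1}(E_r)$ to $\cW^j(Z')$. Let $z'\in[Z']$, and let $v$ be the Gauss point of radius $r$ above it. The map $h$ is finite \'etale over a neighbourhood of $v$, since we are in characteristic $0$. There the trace of the whole form $\eta$ is defined, and its $dT$-component is the series above. Lemmas \ref{lem:gauss} and \ref{lem:trace} give
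\[
\|\Res_r\eta\|_{z'}\le\|\Tr\eta\|_v\le\max_{h(v')=v}\|\eta\|_{v'}.
\]

\emph{Step 3: Cauchy's formula.} Let $Z'$ run through the affinoid open subsets of $\{|h|\le\lambda^{-1}\}$, respectively $\{|h|\ge\lambda\}$, in $\mathbb{A}^1\times Z$, with coordinate $s$. The formulas
\[
\omega_+=\Res_{\lambda^{-2}}\bigl(\dlog(w-s)\wedge\omega(w)\bigr),\qquad
\omega_-=\Res_{\lambda^{2}}\bigl(\dlog(w-s)\wedge\omega(w)\bigr)
\]
define forms on these two sets. They lie in $\cW^j$ by Step 2.

Write $\omega(w)=\omega_0(w)+dw\wedge\omega_1(w)$. The $dw$-component of $\dlog(w-s)\wedge\omega(w)$ is
\[
\frac{\omega_0(w)+ds\wedge\omega_1(w)}{w-s}.
\]
On the overlap of the two sets, this has one simple pole in $E$, with residue $\omega(s)$. Its trace has a simple pole at $T=h(s)$ with the same residue. The residue theorem on an annulus gives $\omega_+-\omega_-=\omega$. Hence $\kappa$ vanishes on $B$.
\end{proof}

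\subsection{Charts}

Let $0\ne\varpi\in\fm$. Let $G\subset\bG_m^d$ be the subgroup of elements $g=1+\varpi s$ with $s\in\bB^d$.

\begin{defn}\label{def:chart}
Let $Z$ be smooth over $S$ of relative dimension $d$. A \emph{$\varpi$-chart} on $Z$ consists of affinoid open subsets $U_2\subset U_1\subset U_0$, an \'etale map $t\colon U_0\to\bG^d_{m,S}$, and an $S$-map $a\colon G\times U_1\to U_0$, written $(g,x)\mapsto gx$, such that:
\begin{enumerate}
\item[(a)] $1x=x$ and $t(gx)=g\,t(x)$;
\item[(b)] $a$ maps $G\times U_2$ into $U_1$, and $g^{-1}(gx)=x$ on $G\times U_2$;
\item[(c)] the tower $U_{1,n}=U_1[t_1^{1/p^n},\dots,t_d^{1/p^n}]$ has an affinoid perfectoid limit $T$, with $\varinjlim\cO(U_{1,n})$ dense in $\cO(T)$.
\end{enumerate}
\end{defn}

Charts are stable under change of the perfectoid base. The following is the precise form of Theorem \ref{thm:introchart}.

\begin{thm}\label{thm:chart}
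In the situation of Lemma \ref{lem:proper}, let $U$ be a neighbourhood of $z$ and let $0\neq\varpi\in\fm$. There is a $\varpi$-chart with $U_0\subset U$ such that $U_2$ is a neighbourhood of $z$.
\end{thm}

\begin{proof}
\emph{Step 1: Moving to a point where derivations are bounded.} We may assume that $U$ is affinoid with \'etale coordinates $y_1,\dots,y_d$. The dual derivations $\partial_i$ are bounded operators on $\cO(U)$. So for small $r\in|C^\times|$, Taylor's formula defines an action $\tau$ on $U$ of the additive polydisc $\bB^d(r)$ of radius $r$. For small $r$, the orbit of $z$ lies in the interior of $U$.

Let $z'$ be the image of the Gauss point of $\bB^d(r)_{H(z)}$ under the orbit map. For $g\in\cO(U)$ we have
\[
|g(z')|=\max_I\ |(\partial^Ig/I!)(z)|\,r^{|I|},
\]
and therefore
\begin{equation}\label{eq:bounded}
|\partial_ig(z')|\le r^{-1}|g(z')|.
\end{equation}
By the quotient rule and density, \eqref{eq:bounded} holds for all $g$ in the ring $\cA$ of functions on neighbourhoods of $z'$.

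It suffices to find a chart in $U$ for which $U_2$ is a neighbourhood of $z'$. Indeed, the preimage of the interior of $U_2$ under the orbit map is then an open set containing the Gauss point. Since $\cO/\fm$ is infinite, this set contains a point $b$ with coordinates in $C$. The pullback of the chart by the automorphism $\tau_b$ of $U$ is as required.

\emph{Step 2: Choosing the coordinates.} Put $K=H(z')$, and let $|\cdot|$ denote its absolute value. Fix $c>1$ with $c^2|\varpi|<1$. By \eqref{eq:bounded}, the numbers
\[
\bigl|\det(\partial_it_k/t_k)\bigr|,\qquad t_1,\dots,t_d\in\cA^\times,
\]
are bounded. They are not all zero. Choose $t_1,\dots,t_d$ for which this number is at least $c^{-1}$ times the supremum. Then $t$ is \'etale on an affinoid neighbourhood $U_0\subset U$ of $z'$.

Let $\delta_1,\dots,\delta_d$ be the derivations dual to the forms $\dlog t_i$. Cramer's rule gives $|\delta_ig|\le c|g|$ for every unit $g\in\cA$. For a non-unit both sides vanish, by \eqref{eq:bounded}. Hence the $\delta_i$ extend to $K$, with norm at most $c$. So do the operators
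\[
D^I=\prod_i\binom{\delta_i}{I_i},
\]
with some finite norm. The map $g\mapsto\sum_ID^I(g)u^I$ is a ring homomorphism $K\to K[[u]]$ sending $t_i$ to $t_i(1+u_i)$.

\emph{Step 3: The estimate $\|D^I\|\le c^{2|I|-1}$ for $I\ne0$.} We know this for $|I|=1$. Let $|I|=n\ge2$, and put $J=\{x\in K:|x|\le c^{2n-2}\}$. For $g,g'\in K^\circ$, induction gives
\[
D^I(gg')-gD^I(g')-g'D^I(g)=\sum_{\substack{I'+I''=I\\ I',I''\ne0}}D^{I'}(g)D^{I''}(g')\in J.
\]
So $D^I\colon K^\circ\to K/J$ is an $\cO$-linear derivation. Its image is killed by a power of $p$. It therefore comes from a $K^\circ$-linear map $\ell\colon N^1_K\to K/J$.

If $x\in K^{\circ\circ}$, then $\ell(x\dlog t_i)=0$. Indeed, choose $b\in C^\times$ with $|x|\le|bt_i|\le1$. Then $x\dlog t_i=\frac{x}{bt_i}\,d(bt_i)$, and $D^I(bt_i)=0$ because $n\ge2$.

Now let $g\in\cA$ with $|g|\le1$, and let $e\in\cO$ with $|e|<c^{-1}$. The identity
\[
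e\,dg=\sum_ie\,\delta_i(g)\dlog t_i
\]
holds in $N^1_K$, because this module is torsion free. Its coefficients $e\,\delta_i(g)$ lie in $K^{\circ\circ}$. Applying $\ell$ gives $eD^I(g)\in J$. Letting $|e|\to c^{-1}$ proves the estimate.

\emph{Step 4: Spreading out.} By Step 3 and the choice of $c$, the series
\[
\phi(g)=\sum_ID^I(g)\,\varpi^{|I|}s^I
\]
defines a continuous $R$-algebra map $K\to K\langle s\rangle$, with $|\phi(g)-g|<|g|$ for $g\ne0$. It thus gives a map $G\times\bar z'\to\bar z'$ which satisfies (a). As $t$ is \'etale, this spreads out to a map $a\colon G\times U_1\to U_0$ satisfying (a), for some neighbourhood $U_1$ of $z'$.

By Lemma \ref{lem:proper}(2) we can take $U_1$ finite \'etale over a rational subset of a polyannulus. This gives (c). Since $a$ maps $G\times\bar z'$ into $\bar z'$, it maps $G\times U_2$ into $U_1$ for a small neighbourhood $U_2$.

Finally, $g^{-1}(gx)$ and $x$ are two lifts of $t(x)$ through the separated \'etale map $t$, and they agree at $g=1$. So they agree on the connected space $G\times\bar z'$. They then agree on $G\times U_2$ after shrinking $U_2$.
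\end{proof}

\subsection{The retraction}

Here $S$ is again an arbitrary affinoid perfectoid space.

\begin{prop}\label{prop:retract}
Fix a $\varpi$-chart.
\begin{enumerate}
\item The map $\varpi^d\cdot\res$ factors in $D(R^+)$ as
\[
R\Gamma(U_0,\cW^j)\to M^j\to R\Gamma(U_2,\cW^j),
\]
where $M^j$ is a $p$-torsion free module in degree $0$ with
\[
M^j/p=\Omega^j_{\bZ[s]}\otimes_\bZ\bigl(\fm\otimes_\cO\cO^+(T)/p\bigr).
\]
The factorization is natural in $S$, at the level of derived $\infty$-categories.
\item If $\omega=\sum_J\omega_J\dlog t_J$ lies in $\cW^j(U_0)$, then $\varpi^j\omega_J\in\cW^0(U_1)$ for all $J$.
\end{enumerate}
\end{prop}

\begin{proof}
For (2), the coefficient of $ds_J$ at $s=0$ in $a^*\omega$ is $\varpi^j\omega_J$. Apply Proposition \ref{prop:disc}(1).

For (1), put $M^j=\varinjlim_nR\Gamma(G\times U_{1,n},\cW^j)$. We first compute this complex. On $U_{1,n}$ the forms $\dlog t_i$ have seminorm at most $|p^n|$. So the colimit of the sheaves $\cQ^k_{U_{1,n}}$ on $|T|=\varprojlim|U_{1,n}|$ vanishes for $k>0$. For $k=0$ it is $\cO_T/\cO_T^{\circ\circ}$, which is acyclic because $T$ is affinoid perfectoid. Proposition \ref{prop:disc}(2) now gives
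\[
\varinjlim_nR\Gamma(G\times U_{1,n},\cQ^j)=\Omega^j_{\bZ[s]}\otimes_\bZ\cO(T)/\cO(T)^{\circ\circ}.
\]
By (c), the module $\varinjlim_n\Omega^j(G\times U_{1,n})$ surjects onto this. Hence $M^j$ lies in degree $0$ and has the stated reduction.

The first map of the factorization is pullback along $G\times U_1\to U_0$, $(g,x)\mapsto g^{-1}x$. To define the second, consider
\[
q_n\colon D_n=(G\times U_2)\times_{a,U_1}U_{1,n}\longrightarrow G\times U_2.
\]
This is finite \'etale of degree $p^{nd}$. Put
\[
\Theta=\bigwedge_{i=1}^d\dlog\bigl((1+\varpi s_i)t_i\bigr)
\]
on $G\times U_2$. The functions $(1+\varpi s_i)t_i$ have $p^n$-th roots on $D_n$. So $p^{-nd}q_n^*\Theta$ is a wedge product of logarithmic forms. By Lemma \ref{lem:trace}, the formula
\[
\omega\longmapsto\Tr\bigl(p^{-nd}q_n^*\Theta\wedge\omega\bigr)=\Theta\wedge p^{-nd}\Tr(\omega)
\]
defines a map of sheaves $q_{n*}\cW^j\to\cW^{j+d}$ on $[G\times U_2]$. These maps are compatible as $n$ varies. Note that $q_{n*}$ is exact on sheaves on $[D_n]$.

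Let $\pi$ be the projection from $[G\times U_2]$ to $[U_2]$. By Proposition \ref{prop:disc}, taking the coefficient of $ds_1\wedge\dots\wedge ds_d$ at $s=0$ defines a map
\[
R\pi_*\cW^{j+d}=\pi_*\cW^{j+d}\to\cW^j.
\]
The second map of the factorization is the composite
\[
M^j\to\varinjlim_nR\Gamma(D_n,\cW^j)\to R\Gamma(G\times U_2,\cW^{j+d})\to R\Gamma(U_2,\cW^j),
\]
where the first arrow comes from $D_n\to G\times U_{1,n}$, $(g,x,x_n)\mapsto(g,x_n)$.

By (b), the resulting map $D_n\to U_0$ is $(g,x,x_n)\mapsto x$. So the total composite is restriction to $U_2$, followed by the endomorphism of the sheaf $\cW^j_{U_2}$ which sends $\omega$ to the coefficient of $ds_1\wedge\dots\wedge ds_d$ in $\Theta\wedge\omega$ at $s=0$. This coefficient is $\varpi^d\omega$.

All the maps used are $R^+$-linear maps of sheaves compatible with change of $S$, or the inverse of $\pi_*\to R\pi_*$. This gives the naturality.
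\end{proof}

When a good model exists, one set of coordinates works for all $\varpi$.

\begin{cor}\label{cor:model}
Let $\Spf(B)$ be \'etale over one of the following:
\begin{enumerate}
\item $\Spf R^+\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$;
\item $\Spf R^+\langle t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}\rangle/(t_0\cdots t_r-b)$, where $R$ is an algebraically closed field, $R^+=R^\circ$, and $0\ne b\in R^+$.
\end{enumerate}
Let $U$ be its generic fiber. Then $R\Gamma(U,\cW^j)=\bigoplus_{|J|=j}\fm B\cdot\dlog t_J$, where $J\subset\{1,\dots,d\}$.
\end{cor}

\begin{proof}
The standard tower over $U$ is affinoid perfectoid (cf.\ \cite[\S3]{CK} in the second case). We have $\cO(U)^{\circ\circ}=\fm B$. In the first case this holds because $B$ is a direct summand of the integral perfectoid ring of the tower. In the second case it holds because the special fiber is reduced.

The substitution $t_i\mapsto(1+\varpi s_i)t_i$, with the inverse scaling of $t_0$ in the second case, is the identity modulo $\varpi$. By \'etaleness it lifts uniquely to $B\to B\langle s\rangle$. So for each $\varpi$ there is a $\varpi$-chart with $U_0=U_1=U_2=U$.

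By Proposition \ref{prop:retract}(1), $\fm$ kills $H^i(U,\cW^j)$ for $i>0$. As $\cW^j=\fm\otimes\cW^j$, these groups vanish. Proposition \ref{prop:retract}(2) gives the description of $H^0$ in the same way.
\end{proof}

\section{Perfectness and base change}\label{sec:perf}

In this section $f\colon X\to Y$ is smooth and proper of relative dimension $d$, and $S\to Y$ is strictly totally disconnected. For $v\in[S]=\pi_0(S)$, the corresponding component of $S$ is $\Spa(C_v,C_v^+)$ with $C_v$ algebraically closed. The map $R\to C_v$ is surjective.

\subsection{Base change}

\begin{thm}\label{thm:bc}
For every affinoid perfectoid $S'=\Spa(R',R'^+)\to S$, the map
\[
R\Gamma(X_S,\cW^j/p)\otimes_{R^+/p}R'^+/p\to R\Gamma(X_{S'},\cW^j/p)
\]
is an isomorphism.
\end{thm}

\begin{proof}
The map $R^+/p\to R'^+/p$ is flat \cite[Proposition 7.23]{Sch17}, so tensoring with it commutes with cohomology on qcqs spaces. For a quasi-compact open $V\subset X_S$, let $\mathcal K(V)$ be the cone of the corresponding map for $V$. This defines a bounded below complex of sheaves $\mathcal K$, with $\mathcal K=\fm\otimes\mathcal K$. It suffices to show that $\fm$ kills the cohomology of the stalks of $R\beta_*\mathcal K$.

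Let $U$ be a neighbourhood of $z\in[X_S]$, and choose a $\varpi$-chart as in Theorem \ref{thm:chart}. By Proposition \ref{prop:retract}, the map $\varpi^d\cdot\res\colon\mathcal K(U)\to\mathcal K(U_2)$ factors through a direct sum of copies of the cone of
\[
\fm\otimes\cO^+(T)/p\otimes_{R^+/p}R'^+/p\to\fm\otimes\cO^+(T\times_SS')/p.
\]
This map is an isomorphism, by the construction of fiber products of perfectoid spaces. So $\varpi^d$ kills the cohomology of the stalk at $z$, for every $\varpi\in\fm$.
\end{proof}

\subsection{Perfectness}

We need the compactness of restriction maps for functions, in an integral form.

\begin{lem}\label{lem:compact}
Let $V$ be an affinoid neighbourhood of $z\in[X_S]$. Let $0\neq\epsilon\in\fm$ and $n\ge1$. There is a smaller affinoid neighbourhood $V''$ such that
\[
\epsilon\cdot\res\colon\cW^0(V)/p^n\to\cW^0(V'')/p^n
\]
factors through a finite projective $R^+/p^n$-module.
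\end{lem}

\begin{proof}
Choose topological generators $x_1,\dots,x_m\in\cO^+(V)$ of $\cO(V)$ over $R$. Choose $c$ such that $p^c\cO^+(V)$ lies in the image of $R^+\langle x\rangle$. By Lemma \ref{lem:proper}(1), there are monic polynomials $P_i$ over $R^+$ with $|P_i(x_i)(z)|<|p^{n+c+1}|$. Let $V'\subset V$ be the neighbourhood on which all $|P_i(x_i)|\le|p^{n+c+1}|$. Division by the $P_i$ writes each $g\in\cO^+(V)$ as
\begin{equation}\label{eq:division}
g=g'+g'',\qquad g'\in\sum_Ip^{-c}R^+x^I,\qquad|g''|\le|p^{n+1}|\ \text{ on }V'.
\end{equation}
Here $I$ runs through a fixed finite set.

Let $v\in[S]$ be the image of $z$. Let $\Sigma$ be the set of $C_v$-rational points of the fiber over $v$ which lie in the interior of $V'$. The point $z$ lies in the closure of $\Sigma$. The $x^I$ span a finite-dimensional $C_v$-space $E$ of bounded functions on $\Sigma$. Choose a basis $e_1,\dots,e_l$ of $E$, and points $\sigma_1,\dots,\sigma_l\in\Sigma$ at which $|\det(e_i(\sigma_k))|$ is close to its supremum. Let $h_1,\dots,h_l\in E$ satisfy $h_i(\sigma_k)=\delta_{ik}$. By Cramer's rule we can arrange that $\sup_\Sigma|\epsilon h_k|<1$.

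Lift the $h_k$ to $R$-linear combinations of the $x^I$. Extend the $\sigma_k$ to sections $S_1\to V'$ over a clopen neighbourhood $S_1$ of $v$. This is done by lifting the values of \'etale coordinates to $R$ and spreading out. Put
\[
\Pi(g)=\sum_kg(\sigma_k)h_k.
\]
The function $\Pi(x^I)-x^I$ vanishes on $\Sigma$, hence at $z$. So there is a neighbourhood $V''\subset V'$ of $z$, lying over $S_1$, on which $|\epsilon h_k|<1$ and $|\Pi(x^I)-x^I|\le|p^{n+c+1}|$.

By \eqref{eq:division}, we have $|\epsilon\Pi(g)-\epsilon g|\le|p^{n+1}|$ on $V''$ for all $g\in\cW^0(V)$. Thus $\epsilon\cdot\res$ agrees modulo $p^n$ with $\epsilon\Pi$, which factors through $\cO^+(S_1)^l$.
\end{proof}

\begin{thm}\label{thm:perf}
The complex $R\Gamma(X_S,\cW^j)$ is derived $p$-complete, and $R\Gamma(X_S,\cW^j/p^n)$ is almost perfect over $R^+/p^n$ for every $n$.
\end{thm}

\begin{proof}
Let $U$ be a neighbourhood of $z$, and let $0\ne\varpi\in\fm$. Choose a $\varpi$-chart in $U$ as in Theorem \ref{thm:chart}. A map from a module in degree $0$ to $R\Gamma(U_2,\cW^j)$ factors through $H^0$. So by Proposition \ref{prop:retract}(1), $\varpi^d$ times the restriction from $U$ to $U_2$ factors through $\cW^j(U_2)$.

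Choose a second chart inside $U_2$, and let $V$ be its middle open set. By Proposition \ref{prop:retract}(2), $\varpi^{d+j}\cdot\res$ factors as
\[
R\Gamma(U,\cW^j)\to\bigoplus_{|J|=j}\cW^0(V)\cdot\dlog t_J\to R\Gamma(V,\cW^j).
\]
The middle term is $p$-complete. Apply Lemma \ref{lem:glue} on $[X_S]$, using Lemma \ref{lem:proper}(3), with $\cP$ the derived complete complexes. We find that a power of $\varpi$ kills the complex of $C$-vector spaces $R\mathrm{Hom}_\cO(C,R\Gamma(X_S,\cW^j))$. So this complex vanishes, which is the first claim.

By Lemma \ref{lem:compact}, there is a smaller neighbourhood $V''$ such that
\[
\varpi^{d+j+1}\cdot\res\colon R\Gamma(U,\cW^j/p^n)\to R\Gamma(V'',\cW^j/p^n)
\]
factors through a finite projective module. Apply Lemma \ref{lem:glue} with $\cP$ the perfect complexes. It shows that multiplication by $\varpi^{(d+1)(d+j+1)}$ on $R\Gamma(X_S,\cW^j/p^n)$ factors through a perfect complex. The exponent does not depend on $\varpi$, so the second claim follows.
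\end{proof}

\section{The specializations of $\RA$}\label{sec:prism}

In this section we pass from the sheaves $\cW^j$ to prismatic cohomology. As $L_{R^+/\cO}/p=0$, the prismatic cohomology of an $R^+$-algebra is the same over $A_S$ and over $A_{\inf}$. Modulo $(p^m,\xi^m)$, the stalk of $\Prism_{X_S}$ at a point $x$ is therefore the reduction of $\Prism_{V/A_{\inf}}$, where $V=k(x)^+$. Theorem \ref{thm:bouis} applies to this valuation ring.

\subsection{The Hodge-Tate specialization}

The Hodge-Tate comparison \cite[Construction 7.6]{BS} gives $\Prism_{B/A_{\inf}}/(p,\xi)$ a functorial exhaustive filtration, with graded pieces $(\wedge^jL_{B/\cO}/p)[-j]$. By Theorem \ref{thm:bouis}(1), it follows that
\begin{equation}\label{eq:HT}
\mathcal H^j\bigl(\Prism_{X_S}/(p,\xi)\bigr)=\Omega^j_{\cO^+/\cO}/p,
\end{equation}
and that there is no cohomology in negative degrees. By Lemma \ref{lem:W}(2), this sheaf is almost isomorphic to $\cW^j/p$. For $j>d$ it is almost zero and flat over $\cO/p$, hence zero.

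\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:HT}, the complex $R\Gamma(X_S,\Prism_{X_S})/(p,\xi)$ has a finite filtration, natural in $S$. Its graded pieces are almost isomorphic to $R\Gamma(X_S,\cW^j/p)[-j]$. Theorems \ref{thm:perf} and \ref{thm:bc} give both claims for $R\Gamma(X_S,\Prism_{X_S})$. Modulo $(p,\xi)$, the functor $\varphi^*$ is base change along the Frobenius of $R^+/p$. This preserves almost perfect complexes and almost isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}(3)]
Let $\Spf(B)\subset\fX$ be an affine open which is \'etale over a torus, with generic fiber $U$. The map in question is induced by the maps $B\to\cO^+(U)$. By the Hodge-Tate comparison on both sides, it suffices to show that
\[
\Omega^j_{B/R^+}/p\to R\Gamma(U,\Omega^j_{\cO^+/\cO}/p)
\]
is an almost isomorphism. This follows from Corollary \ref{cor:model} and Lemma \ref{lem:W}(2). Neither requires $S$ to be totally disconnected.
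\end{proof}

\subsection{The de Rham specialization}

\begin{proof}[Proof of Theorem \ref{thm:comp}(1)]
The reduction of $\varphi^*\Prism_{B/A_{\inf}}$ modulo $\xi$ is the $p$-completed derived de Rham complex of $B$ over $\cO$. This follows from \cite[Corollary 15.4]{BS} by left Kan extension. By Theorem \ref{thm:bouis}(2), we obtain compatible isomorphisms
\[
(\varphi^*\Prism_{X_S})/(\xi,p^n)\cong\Omega^\bullet_{\cO^+/\cO}/p^n.
\]
After tensoring with $\fm$, the right side is $\cW^\bullet/p^n$. Take cohomology and pass to the limit over $n$. The complex $R\Gamma(X_S,\cW^\bullet)$ is complete by Theorem \ref{thm:perf}, so we get the first claim. The second follows from $\cW^\bullet[\frac1p]=\Omega^\bullet_{X_S/S}$.
\end{proof}

\subsection{Relative $p$-adic \'etale comparison}

\begin{proof}[Proof of Theorem \ref{thm:comp}(2)]
For an $R^+$-algebra $B$, write $\Prism_B=\Prism_{B/A_S}$. Let $\Prism_{B,\mathrm{perf}}$ be the completed colimit of the $A_S$-linear Frobenius maps
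\begin{equation}\label{eq:perf}
\varphi^*\Prism_B\to\Prism_B\to\varphi_*\Prism_B\to\varphi_*^2\Prism_B\to\cdots.
\end{equation}
By \cite[Corollary 8.11]{BS}, its reduction modulo $\xi$ is the arc cohomology of the structure sheaf on $\Spf(B)$.

Take $B=\cO^+(U)$, where $U\subset X_S$ has an affinoid perfectoid Kummer tower $T$. Then $B\to\cO^+(T)$ is an arc cover. The perfectoid rings in its \v{C}ech nerve are almost the rings $\cO^+(T\times_U\dots\times_UT)$. Hence the natural map $\Prism_{B,\mathrm{perf}}\to R\Gamma(U_v,\mathbb{A}_{\inf})$ is an almost isomorphism. Sheafifying, we obtain a map
\begin{equation}\label{eq:etale}
\RA(S)\to R\Gamma(X_{S,v},\mathbb{A}_{\inf}).
\end{equation}

We bound its cone on stalks. Let $V=k(x)^+$. By \eqref{eq:HT}, the complex $\Prism_V$ lies in degrees $[0,d]$, and its $H^0$ has no $\xi$-torsion. By Theorem \ref{thm:bouis}(3) and \cite[Lemma 6.9]{BMS}, the first map of \eqref{eq:perf} for $V$ has an inverse up to $\xi^d$. Each finite composite in \eqref{eq:perf} thus has an inverse up to
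\[
\bigl(\xi\,\varphi^{-1}(\xi)\cdots\varphi^{-n}(\xi)\bigr)^d
\]
for some $n$. This element divides $\mu^d$.

So modulo $(p^m,\xi^m)$, the cone of $\varphi^*\Prism_V\to\Prism_{V,\mathrm{perf}}$ has cohomology killed by $\mu^{2d}$. It lies in a range of degrees depending only on $d$. Moreover, $\mu\in W(\fm^\flat)$ kills every almost zero module on which $p$ is nilpotent. It follows that the cohomology of the cone of \eqref{eq:etale} modulo $(p^m,\xi^m)$ is killed by a power of $\mu$ which does not depend on $m$. Passing to the limit, \eqref{eq:etale} is an isomorphism after inverting $\mu$.

It remains to see that
\[
R\Gamma(X_S,\bZ_p)\,\wh\otimes^L_{\underline\bZ_p(S)}A_S\to R\Gamma(X_{S,v},\mathbb{A}_{\inf})
\]
is an almost isomorphism, for then it too is inverted by $\mu$. This can be checked modulo $(p,\xi)$ and on stalks over $\pi_0(S)$. There it is the primitive comparison theorem over $\Spa(C_v,C_v^+)$ \cite[Theorem 5.1]{Sch13}.
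\end{proof}

\section{Applications}\label{sec:app}

\subsection{Continuity of torsion}

We recall three facts from \cite[\S2]{Sch13}, about modules over the ring of integers of a complete algebraically closed extension of $C$.
\begin{enumerate}
\item Submodules of almost finitely generated modules are almost finitely generated.
\item For each $\epsilon\in\fm$, such a module is $\epsilon$-isomorphic to a finitely presented one. This means that there are maps in both directions whose composites are multiplication by $\epsilon$.
\item The elementary divisors of two $\epsilon$-isomorphic almost finitely generated torsion modules differ by at most the valuation of $\epsilon$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
We treat de Rham cohomology. The proof for Hodge cohomology is the same. If $X_y$ has a smooth or semistable model, Corollary \ref{cor:model} identifies $R\Gamma(X_y,\cW^\bullet)$ with its logarithmic de Rham cohomology tensored with $\fm$. This gives the second claim.

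For the first, choose a surjection $S\to Y$ with $S$ strictly totally disconnected. By Theorem \ref{thm:bc}, the elementary divisors do not change under extension of the algebraically closed ground field. Since $[S]\to[Y]$ is a quotient map, it suffices to prove continuity at each $v\in[S]$. Let $X_v$ be the fiber over $C_v$. Fix $\epsilon\in\fm$ with $|\epsilon|>|p|$. Below, $N$ denotes various integers depending only on $d$.

First, $H=H^i(X_v,\cW^\bullet)$ is almost finitely generated. Indeed, by Theorem \ref{thm:perf} it is derived complete, and $H/pH$ embeds in an almost finitely generated module. So $H$ has a quotient $H'$ by a finitely generated submodule, with $\epsilon H'\subset pH'$. The derived complete module $\epsilon H'$ is then divisible by $p/\epsilon$, so it is zero.

Each $H^i(X_v,\cW^\bullet)$ is therefore $\epsilon$-isomorphic to a finite sum of modules $C_v^\circ/(a)$. By density of $|C^\times|$ we may take each $a$ in $\cO$. These modules have projective dimension at most one. We obtain a perfect complex $P$ over $\cO$ and a map
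\[
P\otimes_\cO C_v^+\to R\Gamma(X_v,\cW^\bullet)
\]
whose cone is killed by $\epsilon^N$ in the derived category.

Put $M=R\Gamma(X_S,\cW^\bullet/p^n)$. By Theorem \ref{thm:bc}, its stalk at $v'\in\pi_0(S)$ is $R\Gamma(X_{v'},\cW^\bullet/p^n)$. Since $P$ is perfect, our map modulo $p^n$ extends to a map $P\otimes_\cO R^+/p^n\to M$, after replacing $S$ by a clopen neighbourhood of $v$.

The cone $Q$ of this map is almost perfect, by Theorem \ref{thm:perf}. Write multiplication by $\epsilon$ on it as $Q\to P'\to Q$, with $P'$ perfect. The map $P'\to Q$ is killed by $\epsilon^N$ on the stalk at $v$. As $P'$ is perfect, the same holds on a clopen neighbourhood of $v$. There $\epsilon^{N+1}$ kills $Q$.

So for all $v'$ near $v$, the module $H^i(X_{v'},\cW^\bullet/p^n)$ is $\epsilon^N$-isomorphic to $H^i(P/p^n)\otimes_\cO C_{v'}^\circ$, for a larger $N$. The elementary divisors of the latter do not depend on $v'$. Letting $|\epsilon|\to1$ proves continuity.
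\end{proof}

\subsection{Torsion in semistable fibers}

We end with a consequence whose statement involves no almost mathematics.

\begin{cor}
Let $f\colon X\to Y$ be smooth and proper, with $Y$ affinoid. Let $\Sigma\subset[Y]$ be the set of points whose geometric fiber has a proper semistable model with torsion free logarithmic de Rham cohomology in all degrees. If $y$ lies in the closure of $\Sigma$, then every proper semistable model of $X_y$ has torsion free logarithmic de Rham cohomology.
\end{cor}

\begin{proof}
Normalize the valuation by $v(p)=1$. On $\Sigma$, all elementary divisors of the cohomology modulo $p^n$ lie in $\{0,n\}$. By Theorem \ref{thm:cont}, the same holds at $y$, for every $n$. The logarithmic de Rham cohomology of a proper semistable model of $X_y$ is computed by a perfect complex over a valuation ring. A nonzero torsion summand of length $\gamma$ would give the elementary divisor $\gamma$ modulo $p^n$ for each $n>\gamma$. So there is no such summand.
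\end{proof}

\end{document}
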